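# Circuit lower bounds from Extended Frege lower bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pich and Santhanam derived P ≠ NP from Extended Frege (EF) lower bounds under two hypotheses: a feasibly provable circuit lower bound, and a feasibly provable reduction from learning to inverting one-way functions. Arteche, Khaniki, Pich and Santhanam removed the second hypothesis, but needed lower bounds for the stronger system iEF and concluded #P ⊄ FP/poly. They asked whether EF suffices.

We show that it does. We also strengthen the conclusion to Mod_pP ⊄ P/poly for every prime p, weaken the remaining hypothesis of Pich and Santhanam, and prove an analogue for Frege and NC¹. For graph or tensor non-isomorphism tautologies we obtain P ≠ NP without the second hypothesis.

## 1. Introduction

Let r be the truth table of a function on ℓ bits, and let s ≤ 2^ℓ. We use three propositional formulas, each of size 2^{O(ℓ)}.

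- tt(r,s): no circuit of size at most s computes r.
- avg(r,s): no such circuit agrees with r on more than a 1/2 + 1/s fraction of inputs.
- avg^F(r,s): the same as avg(r,s), with formulas in place of circuits.

EF + A is EF with all substitution instances of A as extra axioms. Frege + A is defined likewise.

### Previous results

The main theorem of Pich and Santhanam [PS] derives P ≠ NP from three assumptions.

- **(I)** S¹₂ proves that a function in E is hard on average for circuits of size 2^{ℓ/4}.
- **(II)** S¹₂ proves that a polynomial-time reduction turns circuits inverting a polynomial-time function h into learners for circuits of size n^t.
- **(L)** For some functions g_n that polynomial-size circuits cannot (1/2 + 1/n)-approximate, the tautologies tt(g_n,n^t) have no polynomial-size EF proofs.

The reduction in (II) is not known to exist, provably or otherwise.

The best previous result without (II) is due to Arteche, Khaniki, Pich and Santhanam [AKPS]. If Implicit Extended Frege (iEF), extended by axioms avg(r_ℓ,2^{ℓ/4}), is not polynomially bounded, then #P ⊄ FP/poly. They ask whether iEF can be replaced by the quantified system G, "or even by Extended Frege". Their proof formalizes the sum-check protocol, which requires reasoning about exponentially long sums. See [KPS] for a recent account of these connections.

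In the algebraic setting, lower bounds for the Ideal Proof System imply VP ≠ VNP [GP].

### New results

The main theorem has no provability hypothesis.

**Theorem 1.** Let p be a prime.

(a) If Mod_pP ⊆ P/poly, there is a constant c with the following property. For every tautology τ, every truth table r on ℓ bits, and every s with (|τ|+ℓ)^c ≤ s ≤ 2^ℓ, there is a proof of τ in EF + tt(r,s) of size at most 2^{cℓ²/log s}.

(b) If Mod_pP ⊆ NC¹/poly, the same holds for Frege + avg^F(r,s).

Part (a) implies the theorem of [AKPS]. It needs a lower bound only for EF with the axioms, and it allows worst-case axioms. It also yields the stronger separation ⊕P ⊄ P/poly.

We replace (I) by one of the following hypotheses. In both, the tables r_ℓ are given for all large ℓ and need not be explicit.

- **(H_exp)** For some δ > 0 and some r_ℓ, the formulas tt(r_ℓ,2^{δℓ}) have polynomial-size EF proofs.
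- **(H_poly)** For every k there are r_ℓ such that the formulas tt(r_ℓ,ℓ^k) have polynomial-size EF proofs.

We have (I) ⇒ (H_exp) ⇒ (H_poly). Both new hypotheses hold if EF is polynomially bounded.

**Theorem 2.** Let p be any prime.

(a) Assume (H_exp). If EF is not polynomially bounded, then Mod_pP ⊄ P/poly.

(b) Assume (H_poly). If, for some t, some sequence of tautologies tt(g_n,n^t) has no polynomial-size EF proofs, then Mod_pP ⊄ P/poly.

(c) Assume that avg^F(r_ℓ,2^{δℓ}) has polynomial-size Frege proofs for some δ > 0 and some r_ℓ. If Frege is not polynomially bounded, then Mod_pP ⊄ NC¹/poly.

Part (a) answers the question of [AKPS]. Compared with [PS], part (b) drops (II), reduces (I) to polynomial worst-case hardness, and drops the average-case requirement on g_n.

The next two theorems keep the conclusion P ≠ NP.

**Theorem 3.** Assume (H_exp). If the non-isomorphism tautologies for graphs, or for 3-tensors over F₂, have no polynomial-size EF proofs, then NP ⊄ P/poly.

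**Theorem 4.** Assume (H_exp), (II) and (L). Then no polynomial-size circuits invert h with probability at least 3/4 at all large lengths. In particular, NP ⊄ P/poly.

Theorem 4 is the theorem of [PS] with a weaker hypothesis and a stronger conclusion.

**Limits.** We do not derive P ≠ NP from lower bounds for arbitrary tautologies. Theorem 1(a) with NP in place of Mod_pP would show that NP ⊆ P/poly implies coNP ⊆ AM, since Arthur could send a random r. That collapse is not known; see [HV] for the best known ones. Also, like (I), the hypotheses (H_exp) and (H_poly) go against conjectures of Krajíček and Razborov. Theorem 1 is unaffected by those conjectures.

### Method

We avoid sum-check. Instead we test a Nullstellensatz certificate, evaluated by a Boolean circuit, along lines. A satisfying assignment would force one of polynomially many tests to fail.

These tests differ from a uniformly random test only by permutations acting on each coordinate separately. A circuit lower bound lets even Frege prove that such permutations barely change an average over the Nisan–Wigderson generator [NW]. The unpermuted average can then be evaluated directly.

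The certificate follows [GP] and the zero test of [BS]. The grid argument is modelled on [RS]. The idea of basing probabilistic reasoning on one-bit consistency, and deriving invariance properties from it, appears in the theory APX₁ of [CLOW].

## 2. Conventions

Logarithms are binary. Circuits have fan-in two and may contain constants. We treat EF as Frege operating on circuits [J1].

If A has a short proof, uses of A as an axiom can be eliminated at polynomial cost. If A is not a tautology, it has a false variable-free instance, so everything has a short proof from A.

We use three standard facts.

**(F1)** Frege and EF efficiently evaluate variable-free formulas and replace provably equivalent subformulas. They can split into cases on j formulas at a cost factor of 2^j.

**(F2)** Both systems can count [Bu]. They efficiently reorder and regroup sums of truth values, and add linear inequalities between such sums.

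They therefore handle a finite field F of fixed characteristic p at cost polynomial in |F|. Operations on constantly many elements are handled by tables, and iterated sums are coordinatewise sums modulo p. In particular, every linear consequence of a system of linear equations with constant coefficients has a polynomial-size derivation.

**(F3)** Universal theorems of PV₁ translate into tautologies with polynomial-size EF proofs [Co]. PV₁ counts explicitly listed sets exactly. It proves the correctness of Gaussian elimination [SC] and of the circuits simulating a polynomial-time algorithm.

The variables of avg(r,s) describe a circuit and its computations. Let E(x,e) be a fixed circuit of size at most s, where x ∈ {0,1}^ℓ and e is a tuple of free variables. Substitute the description of E, treating each e_i as a constant gate labelled e_i. This gives a derivation of size 2^{O(ℓ)} of

$$\sum_x [E(x,e)=r(x)]\le (1/2+1/s)\,2^\ell. \tag{1}$$

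If E is a formula, Frege derives (1) from avg^F(r,s) in the same way, substituting subformulas for gate values. Nothing else about the encoding of these axioms is needed in Sections 3 and 4.

Those two sections have two readings. In the first, "the system" is EF + avg(r,s). In the second, it is Frege + avg^F(r,s), and all circuits are formulas.

## 3. Provable invariance of pseudorandom averages

Assume that s exceeds a suitable absolute constant. Put α = ⌊(log s)/3⌋ and S = 2^α, and let m ≤ S.

There are sets T₁,…,T_m ⊆ [κ], each of size ℓ, with pairwise intersections of size at most α, where κ = ℓ⌈6ℓ/α⌉. To construct them, split [κ] into ℓ equal blocks and choose one random element from each block. The result meets a given earlier set in at least α points with probability at most

$$\binom{\ell}{\alpha}\Big(\frac{\alpha}{6\ell}\Big)^\alpha<2^{-\alpha}\le\frac1m.$$

So the sets can be chosen one after another.

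For z ∈ {0,1}^κ, let G(z) = (r(z|T₁),…,r(z|T_m)). For a circuit C(ω,e) with ω ∈ {0,1}^m, define

$$\mu(C)=2^{-\kappa}\sum_z C(G(z),e).$$

Each G(z) is a constant string, so μ(C) is an explicit sum of circuits in the variables e. Call a proof *short* if its size is 2^{O(κ)} = 2^{O(ℓ²/log s)}. Note that s ≤ 2^ℓ ≤ 2^κ.

**Lemma 5.** Let |C| ≤ S, and let U ⊆ [m] have size b ≤ α. The system has a short proof of

$$\Big|\mu(C)-2^{-b}\sum_{\sigma\in\{0,1\}^U}\mu(C|_{U=\sigma})\Big|\le b/s.$$

Moreover, if the axiom is a tautology and C has no variables e, then |μ(C) − Pr_ω[C(ω)=1]| ≤ m/s.

*Proof.* First let U = {i}. Fix the bits of z outside T_i, and write x = z|T_i. For j ≠ i, the bit G(z)_j depends on at most α bits of x, so it has a formula of size O(S).

Substitute these formulas into C and set ω_i = β. This gives a circuit E_β(x,e) of size O(S²) < s, and C(G(z),e) = E_{r(x)}(x,e). For each x, a case split on E₀ and E₁ proves

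$$E_{r(x)}-\frac{E_0+E_1}{2}=\frac{[E_1=r(x)]+[\neg E_0=r(x)]-1}{2}.$$

Apply (1) to E₁ and ¬E₀. The average of the left side over x is then at most 1/s. Applying (1) to ¬E₁ and E₀ shows that it is at least −1/s. Summing over the settings of z outside T_i proves the case b = 1.

For general b, fix the bits of U one at a time. This uses 2^b − 1 instances of the one-bit case, and each level contributes error 1/s.

If the axiom is a tautology, the one-bit inequalities are true. Applying them to all m bits, outside the proof system, gives the last assertion. ∎

A *move of width b* consists of a support U ⊆ [m] with |U| ≤ b and two fixed permutations ρ⁰, ρ¹ of {0,1}^U. Given a control bit e, it applies ρ^e to the coordinates in U. A sequence of L moves defines

$$\pi_e=\rho_1^{e_1}\circ\cdots\circ\rho_L^{e_L}.$$

Put C₀ = C and C_i = C_{i−1}∘ρ_i^{e_i}. We form C_i by substituting formulas of size O(2^b) for the variables in the i-th support. In the Frege reading we require the supports to be disjoint. In both readings, |C_i| ≤ c₀Lb2^b|C| for an absolute constant c₀ ≥ 1.

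**Lemma 6.** If c₀Lb2^b|C| ≤ S, the system has a short proof, with e₁,…,e_L free, of

$$|\mu(C\circ\pi_e)-\mu(C)|\le 2Lb/s.$$

*Proof.* Let U be the i-th support. Apply Lemma 5 to C_{i−1} and to C_i, and split on the single variable e_i. In the case e_i = β, evaluation gives, for each σ,

$$\mu(C_i|_{U=\sigma})=\mu(C_{i-1}|_{U=\rho_i^\beta(\sigma)}).$$

The two sums over σ therefore differ only in their order. Hence |μ(C_i) − μ(C_{i−1})| ≤ 2b/s in both cases. Add these L inequalities. ∎

## 4. From algebraic certificates to propositional proofs

Let φ(a₁,…,a_n) be a 3CNF with k clauses. For j ≤ k, let f_j be the product of at most three factors x_i or 1−x_i that indicates, on Boolean inputs, that clause j is false. Put f_{k+i} = x_i² − x_i.

A *certificate of degree d* over a finite field F is a list of polynomials g_j of degree at most d such that Σ_j g_j f_j = 1. An *evaluator* is a Boolean circuit V computing x ↦ (g_j(x))_j on Fⁿ. In the Frege reading, V has one formula per output bit. We decode bit strings so that every possible output denotes a field element.

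**Proposition 7.** Fix a prime p. There is a constant c with the following property. Suppose φ has a certificate of degree d over a field F of characteristic p and size q ≥ d+5, with evaluator V. If s ≥ (|φ|+q+|V|)^c, the system has a short proof of ¬φ.

The correctness of V is only assumed to be true. It need not be provable.

*Proof.* For x,v ∈ Fⁿ, let Test(x,v) be the conjunction of two conditions.

- (T1) Σ_j V_j(x) f_j(x) = 1.
- (T2) For each j, the table t ↦ V_j(x+tv), for t ∈ F, is that of a polynomial of degree at most d.

Condition (T2) is a fixed system of linear equations in the table entries. So Test has size polynomial in |φ|+q+|V|. It is true for all x and v.

**Claim.** For all constants y,w ∈ Fⁿ there is a polynomial-size proof, not using the axiom, of

$$\varphi(a)\to\neg\bigwedge_{t\ne0}\big(\mathrm{Test}(a+ty,w)\wedge \mathrm{Test}(a+tw,y)\big).$$

*Proof of the claim.* Assume φ(a) and all the displayed tests. Write

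$$Z_{j,t,u}=V_j(a+ty+uw).$$

The i-th coordinate of the argument depends only on a_i. So different expressions for the same point are provably equal, coordinate by coordinate.

By (T2), Z_{j,t,u} has degree at most d in u for each t ≠ 0. It also has degree at most d in t for each u ≠ 0. A polynomial of degree at most q−2 sums to zero over F. Therefore

$$Z_{j,t,0}=-\sum_{u\ne0}Z_{j,t,u}\qquad(t\neq0). \tag{2}$$

Fix j, and split on the at most three variables of f_j. In each case consistent with φ(a), the values λ_t = f_j(a+ty) are constants. They form a polynomial in t of degree at most 3, and λ₀ = 0.

For u ≠ 0, the product λ_t Z_{j,t,u} has degree at most d+3 ≤ q−2 in t. Hence Σ_{t≠0} λ_t Z_{j,t,u} = 0. Combining this with (2) gives

$$\sum_{t\ne0}f_j(a+ty)\,Z_{j,t,0}=0. \tag{3}$$

In each of the at most eight cases, (3) is a linear consequence of the equations (T2), with constant coefficients. So it has a polynomial-size proof by (F2).

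Now sum (3) over j. By (T1), the left side is Σ_{t≠0} 1 = −1, a contradiction. This proves the claim.

**Encoding the tests.** Put M = 2(q−1), b = ⌈log(4Mnq²)⌉ and m = nb. Split ω ∈ {0,1}^m into n blocks of b bits. A block is *valid* if its numerical value is less than q²⌊2^b/q²⌋. Its residue modulo q² then encodes a pair (y_i,w_i) ∈ F².

Let D(ω) say that all blocks are valid and Test(y,w) holds. Since Test is always true,

$$\Pr[D=1]\ge 1-nq^2/2^b\ge 1-\frac1{4M}. \tag{4}$$

For t ≠ 0 and a_i ∈ {0,1}, the maps

$$(y_i,w_i)\mapsto(a_i+ty_i,\;w_i),\qquad (y_i,w_i)\mapsto(a_i+tw_i,\;y_i)$$

are permutations of F². Lift them to blocks by preserving the quotient by q² and fixing invalid values.

Applying one such map in every block gives a map π_a. In total we get a family Π of M maps. Each consists of n moves of width b, with disjoint supports and control bits a₁,…,a_n. For large c, Lemmas 5 and 6 apply to D, and s > 4Mm.

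**The refutation.** Assume φ(a). For each constant ω, the claim gives

$$\sum_{\pi\in\Pi}D(\pi_a(\omega))\le M-1.$$

If ω has an invalid block, this holds because every term vanishes. Average over ω = G(z), and apply Lemma 6 to each π. This gives a short proof of

$$\varphi(a)\to \mu(D)\le 1-\frac1M+\frac{2m}{s}. \tag{5}$$

We may assume that the axiom is a tautology, since otherwise ¬φ has a trivial short proof. Then (4) and Lemma 5 give μ(D) ≥ 1 − 1/(4M) − m/s. As s > 4Mm, the conclusion of (5) is false. It contains no variables, so the system refutes it by evaluation. This yields ¬φ. ∎

**Lemma 8.** If Mod_pP ⊆ P/poly, every unsatisfiable 3CNF φ satisfies the hypothesis of Proposition 7 with q and |V| polynomial in |φ|. If Mod_pP ⊆ NC¹/poly, then V can be taken to consist of formulas.

*Proof.* Put d = 3k+n, and let q be the least power of p that is at least d+5. Define

$$\Phi_0=\prod_{j\le k}(1-f_j),\qquad g_j=\prod_{i<j}(1-f_i)\quad(j\le k).$$

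Telescoping gives Σ_{j≤k} g_j f_j = 1 − Φ₀. Next define

$$\Phi_i=(1-x_i)\,\Phi_{i-1}|_{x_i=0}+x_i\,\Phi_{i-1}|_{x_i=1}.$$

Explicitly,

$$\Phi_i(x)=\sum_{u\in\{0,1\}^i}\Phi_0(u,x_{i+1},\dots,x_n)\prod_{j\le i}\big(u_jx_j+(1-u_j)(1-x_j)\big). \tag{6}$$

Thus deg Φ_i ≤ d. Also Φ_n = 0, because φ is unsatisfiable.

The difference Φ_{i−1} − Φ_i vanishes at x_i = 0 and at x_i = 1. So

$$g_{k+i}=(\Phi_{i-1}-\Phi_i)/(x_i^2-x_i)$$

is a polynomial, and Σ_i g_{k+i} f_{k+i} = Φ₀. This completes the certificate.

By (6), each F_p-coordinate of Φ_i(x) is the residue modulo p of a #P function of φ, i, x and the tables of F. That residue is determined by p nonadaptive Mod_pP queries. To compute g_{k+i}(x), evaluate the quotient with x_i replaced by d+1 values outside {0,1}, and interpolate.

The evaluator therefore has three layers: polynomial-time preprocessing, parallel Mod_pP queries, and polynomial-time postprocessing. Since P ⊆ Mod_pP, each layer has polynomial-size circuits, or formulas under the second hypothesis. So does their composition. ∎

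## 5. Worst-case axioms suffice for EF

The next lemma is the hardness amplification of Sudan, Trevisan and Vadhan [STV]. Jeřábek [J2] formalized hardness amplification for exponential hardness. We need the whole range of parameters, so we give a proof.

**Lemma 9.** There is a constant c₁ with the following property. Let r be a truth table on ℓ bits. Let s ≥ max(ℓ,8) be a power of two with s^{c₁} ≤ 2^ℓ. Then there is a table r′ on ℓ′ bits, with ℓ ≤ ℓ′ ≤ 36ℓ, such that avg(r′,s) has a proof of size 2^{O(ℓ)} in EF + tt(r,s^{c₁}).

*Proof.* Put k = ⌈ℓ/log s⌉ and d = s². Let F be the field of size q = s¹². Identify {0,1}^ℓ with a subset of A^k, where A ⊆ F has size s. Interpolate r by a polynomial R: F^k → F of total degree at most d. Define

$$r'(x,u)=\langle R(x),u\rangle \bmod 2,\qquad u\in\{0,1\}^{\log q}.$$

Suppose a circuit C of size at most s agrees with r′ on more than a 1/2 + 1/s fraction of inputs. We construct a circuit of size s^{O(1)} for r.

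*Lists.* Let

$$c_x(v)=\mathbb E_u(-1)^{C(x,u)+\langle v,u\rangle},\qquad L(x)=\{v:c_x(v)\ge1/s\}.$$

Parseval's identity gives |L(x)| ≤ s². Call x *good* if R(x) ∈ L(x). Since E_x c_x(R(x)) > 2/s, more than a 1/s fraction of points are good.

*Decoding a line.* Give each line in F^k a canonical affine parametrization λ, and put ρ = R∘λ. Give X weight 1 and Y weight d, and put Δ = 2s⁸.

There are more than s¹⁴ = qs² monomials of weight at most Δ. So some nonzero Q(X,Y) of weighted degree at most Δ vanishes at all pairs (t,v) with v ∈ L(λ(t)). By Gaussian elimination, choose such a Q of least Y-degree. The choice depends only on C and the line.

Suppose the line has more than Δ good points. Then Q(X,ρ(X)) = 0, so Q = (Y−ρ)Q₁. Moreover, Q₁(X,ρ(X)) ≠ 0. Otherwise Q₁ would vanish wherever Q does, contradicting minimality. Hence Q₁(t₀,ρ(t₀)) ≠ 0 for all but at most Δ values t₀.

Take such a t₀, and any polynomial σ with σ(t₀) = ρ(t₀). For every j,

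$$Q(X,\sigma)\equiv0 \pmod{(X-t_0)^j}\iff \sigma\equiv\rho \pmod{(X-t_0)^j}.$$

So, given ρ(t₀), we recover the coefficients of ρ around t₀ one at a time, trying q values for each.

*Decoding most points.* Given z and R(z), let A_z(x) run this procedure on the line through z and x, with λ(t₀) = z. It outputs the recovered value at x.

For uniform x and z, the points z + t(x−z) are pairwise independent. The expected number of good ones exceeds s¹¹. By Chebyshev's inequality, at most Δ of them are good with probability at most 4s⁻¹¹.

Given that x ≠ z and given the line, z is uniform on it. Therefore

$$\Pr_{x,z}[A_z(x)\ne R(x)]\le \frac1q+\frac4{s^{11}}+\frac{\Delta}{q}\le\frac3{s^4}\le\frac1{10(d+1)}.$$

Fix a z that achieves this bound, and hardwire z and R(z).

*Decoding all points.* For a direction y, interpolate a value at x from the values A_z(x+ty) at d+1 fixed nonzero t. For every x, this gives R(x) for at least 9/10 of the directions.

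Choose 3ℓ directions greedily. Let err(x) count the chosen directions that fail at x. By averaging, each choice can be made to increase Σ_{x∈{0,1}^ℓ} 2^{err(x)} by a factor of at most 1.1. At the end,

$$2^{\mathrm{err}(x)}\le2^\ell(1.1)^{3\ell}<2^{3\ell/2}.$$

So the majority vote computes r everywhere. It has size at most s^{c₁} for an absolute constant c₁.

*Formalization.* Every probability above is an exact average over a listed set of size 2^{O(ℓ)}. Every choice is made by searching such a set or by Gaussian elimination. The polynomials have explicit coefficient lists, and the field axioms can be checked from the tables.

The argument is therefore a PV₁ proof that a function running in time polynomial in 2^ℓ maps every such C to a circuit for r. Translate it by (F3), and substitute the output circuit into tt(r,s^{c₁}). ∎

## 6. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** Let φ be the Tseitin 3CNF for ¬τ. A proof of ¬φ gives a proof of τ by substituting subformulas of τ for the auxiliary variables. Part (b) now follows from Lemma 8 and Proposition 7.

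For part (a), let s′ be the largest power of two with (s′)^{c₁} ≤ s. Lemma 9 derives avg(r′,s′) from tt(r,s). For large c, Lemma 8 and Proposition 7 prove τ from avg(r′,s′). The total size is

$$2^{O(\ell'^2/\log s')}=2^{O(\ell^2/\log s)}.$$

This proves the theorem. ∎

**Proof of Theorem 2(a) and (c).** Suppose the stated inclusion holds. Given a tautology τ, choose ℓ = O(log|τ|) such that s = 2^{δℓ} ≥ (|τ|+ℓ)^c. Theorem 1 gives a proof of τ from the axiom, of size 2^{O(ℓ)} = |τ|^{O(1)}. Eliminate the axiom using its assumed short proof. So the system is polynomially bounded. ∎

**Proof of Theorem 2(b).** Suppose Mod_pP ⊆ P/poly. Then NP ⊆ P/poly by Valiant–Vazirani [VV]. Let tt(g,n^t) be a tautology. We first compress it, using the prefix idea of [MMW].

Identify inputs with integers. Let i be the largest integer such that some circuit of size at most n^t agrees with g on all x < i. Then i < 2ⁿ. Correct that circuit at i. This gives a circuit C′ of size n^t + O(n) that agrees with g on all x ≤ i.

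By maximality, every circuit C of size at most n^t differs from C′ at some x ≤ i. Finding such an x is an NP search problem on inputs of length poly(n). So some circuit W of size poly(n) solves it. Hence the statement

> if C codes a circuit of size at most n^t, then W(C) ≤ i and C(W(C)) ≠ C′(W(C))

is expressed by a tautology τ of size poly(n).

EF derives tt(g,n^t) from τ in size 2^{O(n)}. It splits on the value of W(C) and evaluates C′ at that value.

Apply Theorem 1(a) to τ with ℓ = ⌈√n⌉ and s = ℓ^k. Choose the constant k so that s ≥ (|τ|+ℓ)^c. The proof has size 2^{O(n)}, and (H_poly) eliminates the axiom. So all tautologies tt(g,n^t) have EF proofs of size 2^{O(n)}. ∎

## 7. P ≠ NP from non-isomorphism tautologies

Let Γ be S_n acting on graphs, or GL_n(F₂)³ acting on n×n×n tensors. For fixed objects X and Y, the non-isomorphism formula is

$$a\in\Gamma\ \to\ a\cdot X\ne Y,$$

with free variables for a. For tensors, the proof complexity of such statements is studied in [GGPS]. We use Lemma 6 to carry out the protocol of [GMW] in EF.

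**Proof of Theorem 3.** We encode group elements by strings ω.

- For tensors, ω is a triple of matrices. It is *valid* if all three are invertible, and then γ(ω) = ω.
- For graphs, ω lists n keys of ⌈2 log n⌉ bits each. It is *valid* if the keys are distinct, and then γ(ω) maps i to the rank of the i-th key.

In both cases a uniform ω is valid with probability at least 1/64.

There is a fixed sequence of L = poly(n) moves of width b = O(log n), together with a polynomial-time function e(a), with the following property. For a ∈ Γ, the map π_{e(a)} preserves validity and invalidity, and for valid ω,

$$\gamma(\pi_{e(a)}(\omega))=\gamma(\omega)\,a. \tag{7}$$

For graphs, sorting writes a as the product of a subsequence of a fixed list of transpositions. Each transposition swaps two keys.

For tensors, Gaussian elimination writes each component of a as the product of a subsequence of a fixed list of elementary matrices. Right multiplication by one of these adds a column to another, which takes n moves of width two.

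PV₁ proves these facts and the associativity of the actions.

Suppose NP ⊆ P/poly, and let X and Y be non-isomorphic. Take a polynomial-size circuit A that recognizes the orbit of X. For Z ∈ {X,Y}, put

$$C_Z(\omega)=[\omega\text{ is valid and }A(\gamma(\omega)\cdot Z)=1].$$

Then Pr[C_X = 1] ≥ 1/64, and C_Y is identically zero.

By (H_exp) and Lemma 9, EF has a polynomial-size proof of some avg(r,s), where ℓ = O(log n) and s is as large a polynomial in n as we need. In particular, this axiom is a tautology. By Lemma 5, μ(C_X) ≥ 1/64 − m/s. Also μ(C_Y) = 0. EF verifies both facts by evaluation.

Now assume in EF that a ∈ Γ and a·X = Y. By (7), C_X(π_{e(a)}(ω)) = C_Y(ω) for every ω. Substituting e(a) in Lemma 6 gives

$$|\mu(C_Y)-\mu(C_X)|\le 2Lb/s.$$

For s > 64(m+2Lb), this is a contradiction. The whole proof has polynomial size. ∎

The proof size is polynomial in n + |A|. By Babai's algorithm [Ba], (H_exp) alone therefore gives quasipolynomial EF proofs of graph non-isomorphism. The algorithm itself need not be formalized.

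## 8. The theorem with hypothesis (II)

We use the following special case of (II), as formalized in [PS, §5]. For every c there are ε > 0 and a polynomial-time map C ↦ B such that S¹₂ proves the statement below. Here ν = ⌊n^ε⌋, and 2^ν is assumed to be a length.

> For every circuit C of size cn^c, at least one of the following holds.
>
> (i) Pr_{x∈{0,1}ⁿ}[h(C(h(x))) = h(x)] < 1/2.
>
> (ii) For every g on ν bits with a circuit of size ν^t, Pr_w[B^g(w) outputs a (1/2+1/ν)-approximator of g] ≥ 1/ν.

These probabilities are Jeřábek's approximate counts, with precisions 1/n and 1/(2ν) respectively.

We need two known facts, whose ingredients are recalled in [PS, §2.3–2.4].

**(A)** APC₁ proves that the approximate counts exist. Its conservative extension HARD^A has a function P_η giving acceptance probabilities with precision η, for 1/η a length [J3]. By Jeřábek's rules for comparison and disjoint unions, that theory proves that P_η(E) is:

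- within O(η) of the mean of its values on the two restrictions of an input bit;
- within O(η) of the value of E, if E is constant;
- within η′ + O(η) of any approximate count for E of precision η′.

**(B)** Suppose S¹₂ + dWPHP(PV) proves a ∀Σ^b₁ statement, and let δ > 0. Then PV₁ proves it, with a polynomial-time witness, given a sufficiently long truth table of polynomial length N that has no circuits of size N^δ. This is [PS, Lemma 1], from [MP].

**Proof of Theorem 4.** The one-bit case of Lemma 5 is also a PV₁ argument, with r and the sets T_i as parameters.

Reason in HARD^A. Assume that r satisfies avg(r,s) and that |E| ≤ S. Put

$$\Delta(E)=|\mu(E)-P_{1/s}(E)|.$$

By Lemma 5 and (A), any input bit can be fixed so that Δ decreases by at most O(1/s). Fix all m bits in this way. The resulting circuit is constant, so its Δ is O(1/s). Hence Δ(E) = O(m/s).

By conservativity, APC₁ proves that, under the same assumptions, every approximate count for E of precision η′ is within η′ + O(m/s) of μ(E).

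Let E₁ and E₂ be the circuits defining the events in (i) and (ii). They have size 2^{O(ν)}. Combining the estimate with (II), the theory S¹₂ + dWPHP(PV) proves the following, for large n and for s at least a suitable polynomial in ν + |E₁| + |E₂|:

> If the sets T_i are as in Section 3, r satisfies avg(r,s), μ(E₁) ≥ 2/3 and μ(E₂) = 0, then no circuit of size ν^t computes g.

This statement is ∀Σ^b₁. By (B), (F3) and (H_exp), its instances have EF derivations of size 2^{O(ν)} from avg(r,s), provided that r has O(ν) variables. By Lemma 9 and (H_exp), we can choose such an r for which avg(r,s) also has an EF proof of size 2^{O(ν)}.

Now suppose that circuits C of size cn^c invert h with probability at least 3/4 for all large n. Every large ν equals ⌊n^ε⌋ for some n = poly(ν). Substitute the corresponding C and g = g_ν.

Lemma 5 gives μ(E₁) ≥ 2/3. The learner B outputs only circuits of size poly(ν), and none of these approximates g_ν. So μ(E₂) = 0. EF checks these two facts, and the conditions on the sets T_i, by evaluation.

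Thus tt(g_ν,ν^t) has EF proofs of size 2^{O(ν)}, contradicting (L). ∎
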